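\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Rz}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lc}{\mathcal{L}}
\DeclareMathOperator{\sgn}{sign}
\DeclareMathOperator{\dive}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Blow-up for two species conserving mass]{Blow-up for two-species
reaction-diffusion systems\\ with conservation of mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the homogeneous polynomial kinetics for which a two-species
reaction-diffusion system conserving mass has global classical solutions in all
dimensions. In particular, the reaction $u^3v^2-u^2v^3$ produces blow-up in high
dimension as soon as the two diffusion coefficients differ.
\end{abstract}

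\maketitle

\section{Introduction}

Nonnegative solutions to reaction-diffusion systems which conserve mass are global
if the reaction is at most quadratic \cite{CGV,FMT,Kanel,Souplet}, or if it is
polynomial and the diffusion coefficients are close enough \cite{CDF,CMT}. Blow-up
is known for reactions designed for the purpose \cite{PS97,PS23}, but the behavior
of a given polynomial kinetics is poorly understood, even for two species. The
standard test case is
\begin{equation}\label{pierre}
u_t-d_1\Delta u=u^3v^2-u^2v^3,\qquad v_t-d_2\Delta v=u^2v^3-u^3v^2,
\end{equation}
which figures among the open problems in the survey by {\sc Pierre}
\cite{Pierre10}. We prove that \eqref{pierre} has classical solutions which blow up
in finite time, for every $d_1\neq d_2$, provided that the dimension $N$ is large.
In fact, we treat all systems
\begin{equation}\label{sys}
u_t-d_1\Delta u=f(u,v),\qquad v_t-d_2\Delta v=-f(u,v),
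\end{equation}
where $d_1,d_2>0$ and $f$ is a homogeneous polynomial of degree $p\ge1$ with
$f(0,v)\ge0\ge f(u,0)$ for $u,v\ge0$. These describe mass action networks of two
species in which all reactions have order $p$ and preserve the number of molecules.
Conservative systems of two species are also basic models of cell polarization
\cite{MJE,Otsuji}. In bounded domains we always impose homogeneous Neumann
conditions.

Two classical arguments give global existence for \eqref{sys} with arbitrary
diffusion coefficients. If $\theta\mapsto f(\theta,1)$ changes sign only once in
$(0,\infty)$, from positive to negative, there are invariant rectangles \cite{CCS}.
If it does not change sign, the duality method of {\sc Hollis, Martin, \& Pierre}
\cite{HMP} applies. What is left out is the case in which $f$ has an
\emph{unstable ratio}, that is, a point $\theta_*>0$ where $f(\cdot,1)$ changes
sign from negative to positive. This forces $p\ge3$, for $t\mapsto f(t,1-t)$ then
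has three zeros in $[0,1]$.

We show that blow-up occurs in every case left out. Call a map $H=(H_1,H_2)$
\emph{quasi-positive} if $H_1(0,v)\ge0$ and $H_2(u,0)\ge0$ for $u,v\ge0$, and set
$$\delta=|d_1-d_2|/(d_1+d_2).$$

\begin{theorem}\label{main}
Let $f$ have an unstable ratio and let $\gamma=1/(p-1)$. There is $\eps>0$,
depending only on $f$, such that the following hold whenever $\delta^2N\ge1/\eps$.
\begin{enumerate}
\item[i)] There is a smooth radial map $\Psi:\Rz^N\to(0,\infty)^2$, with
$\Psi(y)=O(|y|^{-2\gamma})$ at infinity, such that
$(u,v)=(-t)^{-\gamma}\Psi(x/\sqrt{-t})$ solves \eqref{sys} for $x\in\Rz^N$, $t<0$.
\item[ii)] For every smooth bounded domain $\Omega\subset\Rz^N$ and every
$x_0\in\Omega$ there are $T>0$ and smooth positive initial data, constant near
$\partial\Omega$, whose solution is classical on $[0,T)$ and satisfies
$$\lim_{t\nearrow T}\ \sup_{x\in\Omega}\Big|(T-t)^\gamma(u,v)(x,t)
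-\Psi\Big(\frac{x-x_0}{\sqrt{T-t}}\Big)\Big|=0.$$
\item[iii)] Assertion {\rm ii)} remains true, with a different $\Psi$, if $(f,-f)$
is replaced by any quasi-positive polynomial map $H$ of degree $p$ whose
coefficients of degree $p$ differ from those of $(f,-f)$ by at most $\eps$.
\end{enumerate}
\end{theorem}

Together with the two classical arguments, this yields a classification.

\begin{corollary}\label{class}
Fix $f,d_1,d_2$. The solutions to \eqref{sys} are global for all bounded
nonnegative data, in all smooth bounded domains of all dimensions, if and only if
$d_1=d_2$ or $f$ has no unstable ratio.
\end{corollary}

System \eqref{pierre} has the unstable ratio $\theta_*=1$. So does the cubic
kinetics $f=uv(u-v)$ of the network $2X+Y\to3X$, $X+2Y\to3Y$. By contrast, changing
the sign of the reaction in \eqref{pierre} makes all solutions bounded.

Some restriction on the dimension is unavoidable, and the one in Theorem \ref{main}
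has the right order: in Section \ref{kernel} we check that there is no blow-up in
$\Rz^N$ if $\delta\sqrt N\le1/(12(p-1))$. Hence the critical size of $\delta$ is
$N^{-1/2}$, up to constants depending on $f$. We do not compute $\eps$, and we leave
open both the blow-up of \eqref{pierre} in dimension $N\le3$ and the existence of
global \emph{weak} solutions to \eqref{pierre}, which is also asked for in
\cite{Pierre10}.

Section \ref{selfsim} reduces the search for $\Psi$, in the limit
$\delta^2N\to\infty$, to a singular first order system. In Section \ref{proof} we
solve this system by shooting and then return to finite $N$ and to bounded domains.
A comparison with the known examples of blow-up closes Section \ref{kernel}.

\section{Self-similar solutions}\label{selfsim}

We use the maximum norm in $\Rz^2$ and write $q=p-1=1/\gamma$, $F=(f,-f)$, and
$D=\mathrm{diag}(d_1,d_2)$. We deal at once with the map $H$ of Theorem
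\ref{main}.iii. Its homogeneous part of degree $p$, denoted by $\tilde F$, is
quasi-positive as well. Exchanging $u$ and $v$ replaces $f$ by $-f(v,u)$, which has
the unstable ratio $1/\theta_*$, so we may assume $d_1<d_2$.

The function $(-t)^{-\gamma}\Psi(x/\sqrt{-t})$ solves the system with reaction
$\tilde F$ iff
\begin{equation}\label{prof}
\Lc_i\Psi_i=\tilde F_i(\Psi),\qquad
\Lc_i:=\gamma-d_i\Delta+\tfrac12\,y\cdot\nabla,\qquad i=1,2.
\end{equation}
We look for $\Psi(y)=\Phi(\xi)$, where
$$\xi=\frac{|y|^2/(2N)-d_1}{d_2-d_1}\in[-\ell,\infty),\qquad
\ell=\frac{d_1}{d_2-d_1}.$$
In this variable
\begin{gather*}
\Lc_1=\gamma+\xi\partial_\xi-\nu_1\partial_\xi^2,\qquad
\Lc_2=\gamma-(1-\xi)\partial_\xi-\nu_2\partial_\xi^2,\\
\nu_1=2\ell(\xi+\ell)/N,\qquad \nu_2=2(\ell+1)(\xi+\ell)/N.
\end{gather*}
Since $\ell+1\le1/\delta$, the assumption $\delta^2N\ge1/\eps$ gives
\begin{equation}\label{visc}
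0\le\nu_i\le2\eps(1+|\xi|),\qquad 0\le\nu_i'\le2\eps .
\end{equation}
This is the familiar fact that in high dimension the radial Laplacian acts as a
first order operator, see \cite{Davey}. For $\eps=0$ and $\Phi=(U,V)$ we are left
with
\begin{equation}\label{T}
\xi U'=f(U,V)-\gamma U,\qquad (1-\xi)V'=f(U,V)+\gamma V,
\end{equation}
which no longer contains $d_1,d_2,N$. The difficulty is to find a solution which is
smooth across both singular points $\xi=0$ and $\xi=1$. A similar requirement
selects the implosion profiles of \cite{MRRS}. The two points are exchanged by the
symmetry
\begin{equation}\label{sym}
\xi\mapsto1-\xi,\qquad (U,V)\mapsto(V,U),\qquad f(u,v)\mapsto-f(v,u).
\end{equation}

Let us collect some identities for positive solutions to \eqref{T}. Set
$$\theta=U/V,\quad m=V^{-q},\quad n=U^{-q},\quad g(\theta)=f(\theta,1),\quad
h(\theta)=\theta^{-p}g(\theta).$$
Then \eqref{T} is equivalent to
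\begin{equation}\label{M}
(1-\xi)m'+m=-q\,g(\theta),\qquad \xi n'-n=-q\,h(\theta),\qquad \theta=(m/n)^\gamma.
\end{equation}
Differentiation gives $(1-\xi)m''=-qg'(\theta)\theta'$ and
$\xi n''=-qh'(\theta)\theta'$. Hence
$$W:=m'n-mn'=q\,mn\,\theta'/\theta$$
solves the linear homogeneous equation
\begin{equation}\label{W}
W'=\Big(\frac a\xi-\frac b{1-\xi}\Big)W,\qquad
a:=\frac{\theta h'(\theta)}{n},\quad b:=\frac{\theta g'(\theta)}{m}.
\end{equation}
Conservation of mass takes the form
\begin{equation}\label{J}
J'=-(1-\gamma)(U+V),\qquad
J:=(1-\xi)V-\xi U=(U+V)\Big(\frac1{1+\theta}-\xi\Big),
\end{equation}
and \eqref{T} also yields
\begin{equation}\label{theta}
\xi(1-\xi)\frac{\theta'}{\theta}=\frac{f(U,V)\,J}{UV}-\gamma .
\end{equation}

By \eqref{M}, one expects $a(0)=\gamma\theta h'/h$ and $b(1)=-\gamma\theta g'/g$.
In view of \eqref{W}, we shall make these two numbers positive integers. Near
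$\theta_*$ both $g$ and $h$ have the sign of $\theta-\theta_*$ and are
nondecreasing. Moreover, $\theta g'/g=\theta h'/h+p$ has a simple pole at
$\theta_*$ with positive residue. We can therefore fix a large integer $k$ and
$0<\theta_-<\theta_*<\theta_+$ such that
\begin{equation}\label{res}
\gamma\,\frac{\theta h'}{h}(\theta_+)=k=-\gamma\,\frac{\theta g'}{g}(\theta_-),
\qquad \Big(\frac{\theta h'}{h}\Big)'(\theta_+)\ne0\ne
\Big(\frac{\theta g'}{g}\Big)'(\theta_-),
\end{equation}
and such that on $[\theta_-,\theta_+]$ the functions $g,h$ have the sign of
$\theta-\theta_*$ and $g',h'\ge0$. The latter inequalities mean that
\begin{equation}\label{mono}
f_u\ge0\ge f_v\qquad\text{for}\ \ u,v>0,\ \ \theta_-\le u/v\le\theta_+ .
\end{equation}
These choices are compatible with \eqref{sym}.

\section{Proof of Theorem \ref{main}}\label{proof}

Unless otherwise stated, the positive constants $c,C$ depend only on $f$ and on the
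choices just made.

\subsection{Shooting from the unstable ratio}
Let $\hat g,\hat h$ agree with $g,h$ on $[\theta_-,\theta_+]$ and be extended
continuously by constants. Given $\alpha,\beta>0$, we solve \eqref{M}, with
$\hat g,\hat h$ in place of $g,h$, starting from
$$\xi_*=\frac{\alpha}{\alpha+\theta_*^q\beta}\in(0,1),\qquad
m(\xi_*)=\alpha(1-\xi_*),\qquad n(\xi_*)=\beta\xi_* .$$
Thus $\theta(\xi_*)=\theta_*$ and
\begin{equation}\label{int}
\frac{m(\xi)}{1-\xi}=\alpha+q\int_\xi^{\xi_*}\frac{\hat g(\theta(s))}{(1-s)^2}\,ds,
\qquad
\frac{n(\xi)}{\xi}=\beta+q\int_\xi^{\xi_*}\frac{\hat h(\theta(s))}{s^2}\,ds .
\end{equation}
Let $m_+=q\theta_+^qh(\theta_+)$ and $n_-=q\theta_-^{-q}|g(\theta_-)|$.

\begin{lemma}\label{shoot}
The solution exists on $(0,1)$, satisfies $\theta'<0$, and $m,n$ extend to positive
continuous functions on $[0,1]$. The values $m(0)\ge\alpha$ and $n(1)\ge\beta$
depend continuously on $(\alpha,\beta)$. Moreover, $m(0)-m_+$ has the sign of
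$\theta(0)-\theta_+$, and $n(1)-n_-$ has the sign of $\theta_--\theta(1)$.
\end{lemma}

\begin{proof}
At $\xi_*$ we have $W=-mn/(\xi_*(1-\xi_*))<0$. As $\hat g,\hat h$ are Lipschitz,
the computation leading to \eqref{W} shows that $|W'|/|W|$ is locally bounded.
Hence $W<0$, that is $\theta'<0$, as long as the solution exists. The integrals in
\eqref{int} are then nonnegative. They are locally bounded, so the solution exists
on $(0,1)$.

As $\xi\searrow0$, the function $\theta$ has a limit $\theta(0)\in(\theta_*,\infty]$.
By \eqref{int}, $m$ has a finite limit $m(0)\ge\alpha$, which is continuous in
$(\alpha,\beta)$ by dominated convergence, and $n\to q\hat h(\theta(0))>0$. Hence
$\theta(0)$ is finite and $m(0)=q\theta(0)^q\hat h(\theta(0))$. The right-hand side
is a strictly increasing function of $\theta(0)>\theta_*$. The statements at
$\xi=1$ follow by \eqref{sym}.
\end{proof}

The next lemma is the main estimate. Let $\xi_0=1/(1+\theta_*)$.

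\begin{lemma}\label{small}
There is $\eta>0$ such that $\theta(0)<\theta_+$ if $\xi_*\le\xi_0$ and
$\alpha\le\eta$, while $\theta(1)>\theta_-$ if $\xi_*\ge\xi_0$ and $\beta\le\eta$.
\end{lemma}

\begin{proof}
By \eqref{sym} it suffices to prove the first assertion. Let
$\mu=m(\xi_*)\le\eta$ and $\kappa=\xi_0-\xi_*\ge0$, and suppose that
$\theta(\xi_+)=\theta_+$ for some $\xi_+\in[0,\xi_*)$. On $(\xi_+,\xi_*]$ the
truncation is inactive, so \eqref{T}, \eqref{J}, and \eqref{theta} hold, and
$f(U,V)\ge0$. In particular, $V$ is increasing there. Since $J(\xi_*)\ge0$ and
$J'<0$, we have $J>0$ on $[\xi_+,\xi_*)$, that is
\begin{equation}\label{sonic}
\xi<\frac1{1+\theta(\xi)}\qquad\text{for}\ \ \xi_+\le\xi<\xi_* .
\end{equation}
This gives $\xi_0-\xi_+\ge c$.

From \eqref{theta} and $\theta'<0$ we obtain
$V^{p-2}g(\theta_+)J\le\gamma\theta_+$ at $\xi_+$. As $0<J\le V$, it follows that
$J(\xi_+)\le C$. Next, $\theta\ge\theta_*$ entails $J\le(U+V)(\xi_0-\xi)$, so that
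$J(\xi_0-\xi)^{\gamma-1}$ is nonincreasing by \eqref{J}. Hence
\begin{equation}\label{Jb}
J(\xi)\le C(\xi_0-\xi)^{1-\gamma}\qquad\text{for}\ \ \xi_+\le\xi\le\xi_* .
\end{equation}
Since $J(\xi_*)\ge\mu^{-\gamma}\kappa$, we deduce $\kappa\le C\mu$. Put
$r=\sqrt\mu$. If $\eta$ is small, then $\kappa\le r$ and
$\xi_*-r\ge\max\{\xi_+,\xi_0/2\}$. By \eqref{J}, \eqref{Jb}, and the monotonicity
of $V$,
$$(1-\gamma)\,r\,V(\xi_*-r)\le J(\xi_*-r)\le Cr^{1-\gamma},$$
whence $m(\xi_*-r)\ge cr$. On the other hand, \eqref{sonic} shows that
$0\le\theta-\theta_*\le(\xi_0-\xi)/(\xi\xi_0)\le Cr$ on $[\xi_*-r,\xi_*]$. Thus
$g(\theta)\le Cr$ there, and \eqref{int} yields $m(\xi_*-r)\le C(\mu+r^2)=2Cr^2$.
The two bounds are incompatible for small $\eta$.
\end{proof}

\subsection{Crossing the singular points}
We now tune the two parameters and continue the resulting solution to the whole
line.

\begin{lemma}\label{global}
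System \eqref{T} has a solution $\Phi^0\in C^\infty(\Rz;(0,\infty)^2)$ such that
$\theta$ decreases from $\theta_+$ to $\theta_-$ on $[0,1]$, the function
$W/(\xi^k(1-\xi)^k)$ is smooth and nonzero on $[0,1]$, and
\begin{equation}\label{decay}
|\partial_\xi^j\Phi^0(\xi)|\le C_j(1+|\xi|)^{-\gamma-j}\qquad\text{for all}\ \ j\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\alpha_0,\beta_0<\min\{\eta,m_+,n_-\}$ for which $\xi_*=\xi_0$, and consider
the rectangle $[\alpha_0,m_+]\times[\beta_0,n_-]$. On its side $\alpha=\alpha_0$ we
have $\xi_*\le\xi_0$, so that $m(0)<m_+$ by Lemmas \ref{shoot} and \ref{small}. On
the side $\alpha=m_+$ we have $m(0)\ge m_+$. Likewise, $n(1)<n_-$ for
$\beta=\beta_0$ and $n(1)\ge n_-$ for $\beta=n_-$. The Poincar\'e--Miranda theorem
provides a point of the rectangle where $m(0)=m_+$ and $n(1)=n_-$, that is
$\theta(0)=\theta_+$ and $\theta(1)=\theta_-$. By monotonicity the truncation is
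never active, and we have a smooth solution to \eqref{T} on $(0,1)$.

Let us prove smoothness on $[0,1/2]$. We have $a(0)=k\ge1$ by \eqref{res}, so
\eqref{W} gives $W\to0$ as $\xi\searrow0$. Hence $\theta\in C^1[0,1/2]$, and
$m\in C^1[0,1/2]$ by \eqref{M}. If $m,\theta\in C^j$ with $j\ge1$, then
$n,a,b\in C^j$ and $(a-k)/\xi\in C^{j-1}$. Therefore
$$\frac{W(\xi)}{\xi^k}=\mathrm{const}\cdot\exp\int_0^\xi
\Big(\frac{a-k}{s}-\frac b{1-s}\Big)ds$$
is nonzero and of class $C^j$. It follows that $\theta\in C^{j+1}$, and
$m\in C^{j+1}$ by \eqref{M}.

To cross $\xi=0$, write \eqref{T} as $\xi\Phi'=\mathcal F(\xi,\Phi)$, and let
$\Lambda$ be a Lipschitz constant for $\mathcal F$ near $(0,\Phi(0))$. Let $P$ be a
smooth extension of $\Phi$ to the left of $0$. Then $\mathcal F(\xi,P)-\xi P'$
vanishes to infinite order at $0$. For every $j\ge2\Lambda$, the map
$$\rho\mapsto\int_0^\xi\big(\mathcal F(s,P+\rho)-sP'\big)\frac{ds}s$$
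is a contraction, in the norm $\sup|\xi|^{-j}|\rho|$, of the set of continuous
functions with $|\rho|\le|\xi|^j$ on a short interval to the left of $0$. By
uniqueness the fixed points for different $j$ agree near $0$. Thus $\rho$ vanishes
to infinite order, and so do its derivatives, by the equation. Hence $P+\rho$ is a
smooth continuation of the solution. The point $\xi=1$ is handled by \eqref{sym}.

Outside $[0,1]$ the system is regular. Let $s$ be the distance from $[0,1]$. As
long as $U,V>0$ we have $|J|\ge s(U+V)$, so $s^{\gamma-1}|J|$ is nonincreasing in
$s$ by \eqref{J}. Hence $U+V\le Cs^{-\gamma}$ for $s$ bounded away from $0$.
Quasi-positivity gives $-CU\le f(U,V)\le CV$ on bounded subsets of the quadrant.
Thus $dU/ds\ge-CU$ and $dV/ds\ge-CV$ locally, and neither component can vanish.
The solution is therefore global, and \eqref{decay} follows from \eqref{T} by
induction on $j$.
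\end{proof}

\subsection{Nondegeneracy}
The linearization of \eqref{T} at $\Phi^0$, for $w=(\varphi,\psi)$, is
\begin{equation}\label{lin}
\xi\varphi'=f_u\varphi+f_v\psi-\gamma\varphi,\qquad
(1-\xi)\psi'=f_u\varphi+f_v\psi+\gamma\psi .
\end{equation}

\begin{lemma}\label{nondeg}
There is an integer $K_0$ with the following property. If $w\in C^{K_0}(\Rz)$
solves \eqref{lin} on an interval $I\supset(0,\infty)$, then $w=0$ on $I$.
\end{lemma}

\begin{proof}
Take $K_0\ge k+1$. A dot will denote the first variation in the direction $w$ of a
quantity computed from $\Phi^0$. The derivation of \eqref{W}, applied to the
linearization of \eqref{M}, gives
$$\big(\dot W/W\big)'=\frac{\dot a}{\xi}-\frac{\dot b}{1-\xi}\qquad\text{in}\ \ (0,1).$$
Hence $\dot W/W=\dot a(0)\log\xi+O(1)$ as $\xi\searrow0$. In particular,
$\dot W=O(\xi^k|\log\xi|)$. Since $\dot W\in C^k[0,1]$, Taylor's formula improves
this to $\dot W=O(\xi^k)$, and therefore $\dot a(0)=0$. At $\xi=0$, system
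\eqref{M} and its linearization give $n=qh(\theta_+)$ and
$\dot n=qh'(\theta_+)\dot\theta$, so that
$$\dot a(0)=\gamma\,(\theta h'/h)'(\theta_+)\,\dot\theta(0).$$
By \eqref{res} we get $\dot\theta(0)=\dot n(0)=0$, that is $w(0)=0$. Symmetrically,
$w(1)=0$.

We next use the $L^1$ contraction which is typical of two-velocity kinetic models
\cite{LT}. The function $Q=(1-\xi)|\psi|-\xi|\varphi|$ vanishes at $0$ and at $1$.
Almost everywhere in $(0,1)$,
$$Q'=-(1-\gamma)(|\varphi|+|\psi|)+(\sgn\psi-\sgn\varphi)(f_u\varphi+f_v\psi),$$
and the last term is nonpositive by \eqref{mono}. Thus $w=0$ on $[0,1]$.

Finally, near $0$ and $1$ we have $s|w'|\le\Lambda|w|$ in $I$, where $s$ is again
the distance from $[0,1]$ and $\Lambda$ is independent of $w$. So $s^{-\Lambda}|w|$
is nonincreasing in $s$. If we also take $K_0>\Lambda$, it tends to $0$ as
$s\searrow0$. Hence $w$ vanishes near $[0,1]$ in $I$, and then in all of $I$.
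\end{proof}

\subsection{Construction of the profile}
Let $B=F'(\Phi^0)$. By \eqref{decay}, $B$ and its derivatives are bounded and tend
to zero at $\pm\infty$. Fix an integer $K\ge\max\{K_0+1,3,2\sup|B|\}$. Let $X$ be
the space of $w\in C^K([-\ell,\infty);\Rz^2)$ such that $w,\dots,w^{(K)}$ tend to
zero at infinity, and write $\|w\|_j=\max_{i\le j}\sup|w^{(i)}|$. We identify
functions of $\xi$ with radial functions of $y$.

Let $\Gamma_t$ be the heat kernel. The Ornstein--Uhlenbeck semigroup
\begin{equation}\label{OU}
(S(s)w)_i(y)=e^{-\gamma s}\big(\Gamma_{d_i(1-e^{-s})}*w_i\big)(e^{-s/2}y)
\end{equation}
is strongly continuous on $C_0(\Rz^N;\Rz^2)$, and $Rw=\int_0^\infty S(s)w\,ds$
solves $\Lc_i(Rw)_i=w_i$. The operator $R$ gains no derivative uniformly in $\eps$,
but it is small on high derivatives.

\begin{lemma}\label{resolvent}
$R$ maps $X$ into itself and $\|(Rw)^{(j)}\|_0\le\|w^{(j)}\|_0/(\gamma+j)$ for
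$0\le j\le K$.
\end{lemma}

\begin{proof}
Let $E^N_t$ be the heat semigroup of $\Rz^N$ acting on functions of $\rho=|y|^2$.
From
$$E_t^Ne^{-\lambda\rho}=(1+4\lambda t)^{-N/2}e^{-\lambda\rho/(1+4\lambda t)}$$
we get Bochner's identity $(E^N_tw)'=E_t^{N+2}(w')$ for $w=e^{-\lambda\rho}$,
$\lambda>0$. It extends by density to all $w\in C^1[0,\infty)$ such that $w,w'$
vanish at infinity. As $\xi$ is an affine function of $\rho$, it follows that
$(S(s)w)^{(j)}$ vanishes at infinity and is bounded by
$e^{-(\gamma+j)s}\|w^{(j)}\|_0$. It remains to integrate in $s$.
\end{proof}

\begin{lemma}\label{inverse}
If $\eps$ is small, depending only on $f$, then $I-RB$ is invertible on $X$ and its
inverse has norm at most $C$.
\end{lemma}

\begin{proof}
Let $t\in[0,1]$ and $z=w-tR(Bw)$. By Lemma \ref{resolvent} and the choice of $K$,
$$\|w^{(K)}\|_0\le\|z\|_K+\tfrac12\|w^{(K)}\|_0+C\|w\|_{K-1}.$$
Interpolation on the half-line gives $\|w\|_K\le C(\|z\|_K+\|w\|_0)$. Choose $L$
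such that $|B|\le\gamma/2$ for $|\xi|\ge L$. Lemma \ref{resolvent} with $j=0$ now
yields
\begin{equation}\label{apriori}
\|w\|_K\le C\Big(\|z\|_K+\sup_{[-L,L]\cap[-\ell,\infty)}|w|\Big).
\end{equation}
The last term is compact on $X$. Hence $I-tRB$ is semi-Fredholm for all
$t\in[0,1]$, and by homotopy $I-RB$ is Fredholm of index zero.

It thus suffices to prove $\|w\|_K\le C\|w-R(Bw)\|_K$ for small $\eps$. If this
fails, there are parameters $d_1,d_2,N$ along which $\eps\to0$, and functions $w_j$
with $\|w_j\|_K=1$, such that $z_j=w_j-R(Bw_j)$ tends to zero in norm. Extend $w_j$
to $\Rz$ with bounded $C^K$ norm. Along a subsequence,
$\ell_j\to\ell\in[0,\infty]$ and $w_j\to w$ in $C^{K-1}_{\rm loc}(\Rz)$. By
\eqref{apriori}, $w$ does not vanish identically on $(-\ell,\infty)$. Passing to the
limit in $\Lc_i(w_j-z_j)_i=(Bw_j)_i$ by means of \eqref{visc}, we find that $w$
solves \eqref{lin} on $(-\ell,\infty)$. This contradicts Lemma \ref{nondeg}.
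\end{proof}

The function $\Phi=\Phi^0+w$ solves \eqref{prof} provided that
$$w=(I-RB)^{-1}R\big[F(\Phi^0+w)-F(\Phi^0)-Bw+(\tilde F-F)(\Phi^0+w)+e\big],$$
where $e_i=\nu_i\,\partial_\xi^2\Phi_i^0$. By \eqref{visc} and \eqref{decay} we have
$e\in X$ and $\|e\|_K\le C\eps$. The space $X$ is an algebra and the coefficients of
$\tilde F-F$ are at most $\eps$. Therefore, for small $\eps$, the right-hand side is
a contraction of a ball of radius $C\eps$ in $X$. Its fixed point gives a radial
solution $\Psi$ to \eqref{prof}, which is smooth by elliptic regularity and vanishes
at infinity.

Let us check that $\Psi$ is positive. Choose $r>0$ such that $\tilde F$ has
Lipschitz constant at most $\gamma/2$ on the ball of radius $r$. Since $\Phi^0$ is
positive and decays, for small $\eps$ we have at each point either
$\Psi\in(0,\infty)^2$ or $|\Psi|\le r$. Suppose that $\min_{i,y}\Psi_i(y)=-M<0$. At
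a minimum point, \eqref{prof} gives $\tilde F_i(\Psi)\le-\gamma M$. On the other
hand, if $\Psi^+$ is the componentwise positive part, quasi-positivity gives
$$\tilde F_i(\Psi)\ge\tilde F_i(\Psi^+)-\gamma M/2\ge-\gamma M/2 ,$$
a contradiction. So $\Psi_i\ge0$. Then $\tilde F_i(\Psi)\ge-C\Psi_i$, and
$\Psi_i>0$ by the strong maximum principle.

As for the decay, from now on constants may depend on all the data. Let
$0<\beta<\gamma$ and $\omega=(\gamma-\beta)/2$. Outside a large ball we have
$\Lc_i|y|^{-2\beta}\ge\omega|y|^{-2\beta}$ and $|\tilde F(\Psi)|\le\omega|\Psi|$.
Take $M$ such that $|\Psi|\le M|y|^{-2\beta}$ on the boundary of this ball. If
$\Psi_i-M|y|^{-2\beta}$ had a positive maximum $E$, over $i$ and over the exterior
of the ball, we would get $\gamma E\le\omega E$. Hence $\Psi=O(|y|^{-2\beta})$.
Since $2p\gamma=2\gamma+2$, taking $\beta$ close to $\gamma$ gives
$\tilde F(\Psi)=O(|y|^{-2\gamma-1})$. Finally,
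$$\Lc_i\big(|y|^{-2\gamma}-|y|^{-2\gamma-1}\big)
=\tfrac12|y|^{-2\gamma-1}+O(|y|^{-2\gamma-2}),$$
and the maximum principle yields $\Psi=O(|y|^{-2\gamma})$. For $\tilde F=F$ this
proves Theorem \ref{main}.i.

\subsection{Construction of solutions in bounded domains}
We prove Theorem \ref{main}.ii--iii by correcting the initial data along finitely
many unstable directions, as in \cite{CRS}, and by splitting the solution into an
inner and an outer part, as in \cite{CdPM}.

Let $A=D\Delta-\frac12y\cdot\nabla-\gamma+\tilde F'(\Psi)$ on $C_0(\Rz^N;\Rz^2)$.
The semigroup \eqref{OU} has norm $e^{-\gamma s}$. The operator
$\tilde F'(\Psi)S(s)$ is compact for $s>0$, because $S(s)$ is smoothing and
$\tilde F'(\Psi)$ vanishes at infinity. By Duhamel's formula $e^{A}-S(1)$ is
compact. Hence the spectrum of $e^A$ in $\{|\lambda|>e^{-\gamma}\}$ consists of
isolated eigenvalues of finite multiplicity. Fix $\sigma\in(0,\gamma)$ such that
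$\kappa:=\gamma-\sigma<1/(2p)$ and no eigenvalue has modulus $e^{-\sigma}$. The
spectral projection $\Pi$ associated with $\{|\lambda|>e^{-\sigma}\}$ has finite
rank and, for some $\omega>0$,
$$\|e^{sA}(I-\Pi)\|\le Ce^{-(\sigma+\omega)s},\qquad
\|e^{-sA}\Pi\|\le Ce^{(\sigma-\omega)s}\qquad\text{for}\ \ s\ge0.$$
By density, there is a linear map $\Theta$ from the range of $\Pi$ into
$C_c^\infty(\Rz^N;\Rz^2)$ with $\Pi\Theta=I$.

Let $T<1$, $s_0=-\log T$, and
$\|\phi\|_*=\sup_{s\ge s_0}e^{\sigma s}\|\phi(s)\|_\infty$. Given $G$ with
$\|G\|_*<\infty$, the mild solution to
\begin{equation}\label{LP}
\phi_s=A\phi+G,\qquad \phi(s_0)=-\Theta\int_{s_0}^\infty e^{(s_0-s')A}\Pi G(s')\,ds'
\end{equation}
satisfies $\Pi\phi(s)=-\int_s^\infty e^{(s-s')A}\Pi G(s')\,ds'$. The two bounds
above then give $\|\phi\|_*\le C\|G\|_*$, with $C$ independent of $T$.

Assume $x_0=0$. Choose $\chi,\tilde\chi\in C_c^\infty(\Omega;[0,1])$ with $\chi=1$
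near $0$ and $\tilde\chi=1$ on the support of $\chi$. The function
$(u,v)=\chi z+\zeta$ solves the Neumann problem with reaction $H$ if
\begin{align}
z_t-D\Delta z&=\tilde F(z)+\tilde\chi\big(H(z+\zeta)-\tilde F(z)\big)
&&\text{in}\ \ \Rz^N,\label{inner}\\
\zeta_t-D\Delta\zeta&=D\big(2\dive(z\nabla\chi)-z\Delta\chi\big)
+H(\chi z+\zeta)-\chi H(z+\zeta)&&\text{in}\ \ \Omega,\label{outer}
\end{align}
with Neumann conditions for $\zeta$. We prescribe $\zeta(0)=(1,1)$ and write
$$z=\tau^{-\gamma}\big(\Psi(y)+\phi(y,s)\big),\qquad
\tau=T-t,\quad y=x/\sqrt\tau,\quad s=-\log\tau .$$
Then \eqref{inner} becomes $\phi_s=A\phi+G$, where
$$G=\tilde F(\Psi+\phi)-\tilde F(\Psi)-\tilde F'(\Psi)\phi
+\tau^{\gamma+1}\tilde\chi\big(H(z+\zeta)-\tilde F(z)\big).$$
Consider continuous pairs $(\phi,\zeta)$ with $\|\phi\|_*\le1$ and $\sup|\zeta|\le2$,
endowed with the norm $\|\phi\|_*+\sup|\zeta|$. We map such a pair to the solutions
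of \eqref{LP} and \eqref{outer} with frozen right-hand sides.

The polynomial $H(z+\zeta)-\tilde F(z)$ has degree at most $p-1$ in $z$, and
$|z|\le C\tau^{-\gamma}$. Hence $|G|\le C(e^{-2\sigma s}+e^{-\gamma s})$. It follows
that the new $\phi$ has norm at most $C(T^\sigma+T^\kappa)$. The same count of
powers gives this bound for its Lipschitz constant with respect to $(\phi,\zeta)$.

The right-hand side of \eqref{outer} vanishes in a fixed neighborhood of $0$.
Outside this neighborhood $\tau^{-\gamma}\Psi(y)$ is bounded, so
$|z|\le C\tau^{-\kappa}$. The Neumann heat semigroup satisfies
$\|e^{t\Delta}\dive Y\|_\infty\le Ct^{-1/2}\|Y\|_\infty$ for bounded $t$ and
$Y\in C_c(\Omega;\Rz^N)$, by duality with the $L^1$ gradient estimate of
\cite[Lemma 1.3]{Winkler}. Thus the new $\zeta$ differs from $(1,1)$ by at most
$$C\int_0^t\big((t-t')^{-1/2}(T-t')^{-\kappa}+(T-t')^{-p\kappa}\big)\,dt'
\le C\big(T^{1/2-\kappa}+T^{1-p\kappa}\big).$$
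Its Lipschitz constant obeys the same bound.

For small $T$ we have therefore a contraction, and we take its fixed point. The
function $\phi(s_0)$ is smooth, of size $O(T^\sigma)$, and supported in a compact
set independent of $T$. Hence $\Psi+\phi(s_0)>0$ for small $T$. The initial datum
$\chi z(0)+(1,1)$ is thus smooth, positive, and constant near $\partial\Omega$. The
function $\chi z+\zeta$ is a weak solution which is bounded on $[0,T']$ for all
$T'<T$, so it is the classical solution. Finally,
$$\tau^\gamma(u,v)-\Psi(y)=\chi\phi+\tau^\gamma\zeta-(1-\chi)\Psi(y)=O(\tau^\sigma)$$
uniformly in $\Omega$. Theorem \ref{main} is proved.

\subsection{Proof of Corollary \ref{class}}
If $d_1\ne d_2$ and $f$ has an unstable ratio, Theorem \ref{main}.ii applies for
large $N$. If $d_1=d_2$, then $u+v$ solves the heat equation and is bounded.

Assume that $f$ has no unstable ratio. Then $g$ changes sign at most once in
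$(0,\infty)$. If it does so at $\theta_0$, then $f\ge0$ for $u\le\theta_0v$ and
$f\le0$ for $u\ge\theta_0v$. All rectangles $[0,\theta_0M]\times[0,M]$ are then
invariant. Otherwise $f$ has a sign in the quadrant, say $f\le0$. In this case we
use the theorem of \cite{HMP}, see also \cite{Pierre10}: a quasi-positive system
with polynomial reactions $(f_1,f_2)$ such that $f_1\le0$ and $f_1+f_2\le0$ has
global classical solutions for bounded nonnegative data.

\section{A heat kernel argument}\label{kernel}

We now show that the dependence on $\delta$ and $N$ in Theorem \ref{main} cannot be
improved. As in \cite{CDF}, we regard the equation for $u+v$ as a perturbation of
the heat equation with the mean diffusion coefficient. In place of maximal $L^r$
regularity, $r>(p-1)(N+2)/2$, we use a pointwise bound on $\Delta\Gamma_t$. The
final interpolation is in the spirit of \cite{FMT,Kanel}.

\begin{theorem}\label{converse}
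Let $p\ge2$ and $\delta\sqrt N\le1/(12(p-1))$. Then all solutions to \eqref{sys} in
$\Rz^N$ with bounded nonnegative data are global.
\end{theorem}

\begin{proof}
Rescaling $x$, we may assume $d_1+d_2=2$. Then $w=u+v$ solves
$w_t-\Delta w=\Delta\tilde w$, where $\tilde w=(d_1-1)u+(d_2-1)v$ satisfies
$|\tilde w|\le\delta w$.

Put $\rho=|x|^2/(4t)-N/2$, so that $\Delta\Gamma_t=\rho\,\Gamma_t/t$, and let
$a=1/(2\sqrt N)$. From $\log(1\pm a)\ge\pm a-a^2$ we get
$\Gamma_{t/(1\pm a)}\ge e^{-1/8}e^{\mp a\rho}\,\Gamma_t$. Since
$\cosh(a\rho)\ge a|\rho|$,
\begin{equation}\label{ker}
|\Delta\Gamma_t|\le\frac{e^{1/8}\sqrt N}{t}
\big(\Gamma_{t/(1+a)}+\Gamma_{t/(1-a)}\big).
\end{equation}
The function $Y(t,r)=\|\Gamma_r*w(t)\|_\infty$ is nonincreasing in $r$. Duhamel's
formula and \eqref{ker} give
$$Y(t,r)\le\|w(0)\|_\infty+2e^{1/8}\delta\sqrt N\int_0^t
\frac{Y\big(s,\frac23(t-s+r)\big)}{t-s+r}\,ds .$$
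Suppose that the maximal existence time $T$ is finite, and let $T'<T$ and
$\beta=1/(2(p-1))\le1/2$. Let $Z$ be the supremum of $r^\beta Y(t,r)$ over
$t\le T'$ and $0<r\le2T$, which is finite. As $2e^{1/8}(3/2)^\beta<3$, we obtain
$$Z\le(2T)^\beta\|w(0)\|_\infty+\frac{3\delta\sqrt N}{\beta}Z
\le(2T)^\beta\|w(0)\|_\infty+\frac Z2 .$$
So $Z$ is bounded independently of $T'$.

Let $M=1+\sup_{t\le T'}\|w(t)\|_\infty$ and $0<r\le T$. We apply Duhamel's formula
to $u$ and to $v$ on $[\max\{t-r,0\},t]$. Since $1/2\le d_i\le3/2$, this gives
$$M\le1+2\|w(0)\|_\infty+2Z(r/2)^{-\beta}+CrM^p .$$
Choosing $r=cM^{1-p}$ with $c$ small, we find $M\le C+CM^{1/2}+M/2$, where $C$ is
independent of $T'$. Hence the solution is bounded on $[0,T)$, which contradicts
the maximality of $T$.
\end{proof}

\subsection{The results by Pierre \& Schmitt and by Wang}
The first examples of blow-up with control of mass are due to {\sc Pierre \&
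Schmitt} \cite{PS97}, for inhomogeneous Dirichlet conditions. In \cite{PS23} they
reach superquadratic growth in high dimension, and they also give examples with
Neumann conditions and examples in low dimension. Their solutions are explicit, and
the reaction terms are fitted to them. In Theorem \ref{main} the kinetics and the
pair $d_1\ne d_2$ are prescribed, mass is exactly conserved, and the only thing we
choose, besides the data, is the dimension.

For a prescribed conservative kinetics, {\sc Wang} \cite{Wang} has recently
constructed blow-up on the line for the reaction $f=-u\exp(v^\rho)$, with $d_2/d_1$
slightly larger than one and $\rho>d_2/(d_2-d_1)$. The corresponding mechanism had
been described formally in \cite{HLV}. There $f$ has a sign and one component stays
bounded, a situation in which polynomial growth cannot produce blow-up \cite{HMP}.
In our solutions both components blow up at the same rate.

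Finally, Theorem \ref{main}.iii covers the dissipative variant
$$H=\big(\lambda u^3v^2-u^2v^3,\ u^2v^3-u^3v^2\big),\qquad 1-\eps\le\lambda<1,$$
of \eqref{pierre}. Here $H_1+H_2\le0$ and $H_1+\lambda H_2\le0$, so the reaction is
a priori bounded in $L^1$ and global weak solutions exist \cite{Pierre03,Pierre10}.
By our result, they need not be classical.

\begin{thebibliography}{99}

\bibitem{CDF} J.~A. Ca\~nizo, L.~Desvillettes, K.~Fellner. Improved duality
estimates and applications to reaction-diffusion equations. {\em Comm. Partial
Differential Equations}, 39:1185--1204, 2014.

\bibitem{CGV} M.~C. Caputo, T.~Goudon, A.~F. Vasseur. Solutions of the 4-species
quadratic reaction-diffusion system are bounded and $C^\infty$-smooth, in any space
dimension. {\em Anal. PDE}, 12:1773--1804, 2019.

\bibitem{CCS} K.~N. Chueh, C.~C. Conley, J.~A. Smoller. Positively invariant regions
for systems of nonlinear diffusion equations. {\em Indiana Univ. Math. J.},
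26:373--392, 1977.

\bibitem{CRS} C.~Collot, P.~Rapha\"el, J.~Szeftel. On the stability of type I blow
up for the energy super critical heat equation. {\em Mem. Amer. Math. Soc.},
260(1255), 2019.

\bibitem{CdPM} C.~Cort\'azar, M.~del Pino, M.~Musso. Green's function and
infinite-time bubbling in the critical nonlinear heat equation. {\em J. Eur. Math.
Soc.}, 22:283--344, 2020.

\bibitem{CMT} B.~P. Cupps, J.~Morgan, B.~Q. Tang. Uniform boundedness for
reaction-diffusion systems with mass dissipation. {\em SIAM J. Math. Anal.},
53:323--350, 2021.

\bibitem{Davey} B.~Davey. Parabolic theory as a high-dimensional limit of elliptic
theory. {\em Arch. Ration. Mech. Anal.}, 228:159--196, 2018.

\bibitem{FMT} K.~Fellner, J.~Morgan, B.~Q. Tang. Global classical solutions to
quadratic systems with mass control in arbitrary dimensions. {\em Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire}, 37:281--307, 2020.

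\bibitem{HLV} M.~A. Herrero, A.~A. Lacey, J.~J.~L. Vel\'azquez. Global existence for
reaction-diffusion systems modelling ignition. {\em Arch. Rational Mech. Anal.},
142:219--251, 1998.

\bibitem{HMP} S.~L. Hollis, R.~H. Martin, M.~Pierre. Global existence and
boundedness in reaction-diffusion systems. {\em SIAM J. Math. Anal.}, 18:744--761,
1987.

\bibitem{Kanel} Ya.~I. Kanel'. Solvability in the large of a system of
reaction-diffusion equations with the balance condition. {\em Differential
Equations}, 26:331--339, 1990.

\bibitem{LT} P.-L. Lions, G.~Toscani. Diffusive limit for finite velocity Boltzmann
kinetic models. {\em Rev. Mat. Iberoamericana}, 13:473--513, 1997.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski, J.~Szeftel. On the implosion
of a compressible fluid I: Smooth self-similar inviscid profiles. {\em Ann. of
Math.}, 196:567--778, 2022.

\bibitem{MJE} Y.~Mori, A.~Jilkine, L.~Edelstein-Keshet. Wave-pinning and cell
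polarity from a bistable reaction-diffusion system. {\em Biophys. J.},
94:3684--3697, 2008.

\bibitem{Otsuji} M.~Otsuji et al. A mass conserved reaction-diffusion system captures
properties of cell polarity. {\em PLoS Comput. Biol.}, 3:e108, 2007.

\bibitem{Pierre03} M.~Pierre. Weak solutions and supersolutions in $L^1$ for
reaction-diffusion systems. {\em J. Evol. Equ.}, 3:153--168, 2003.

\bibitem{Pierre10} M.~Pierre. Global existence in reaction-diffusion systems with
control of mass: a survey. {\em Milan J. Math.}, 78:417--455, 2010.

\bibitem{PS97} M.~Pierre, D.~Schmitt. Blowup in reaction-diffusion systems with
dissipation of mass. {\em SIAM J. Math. Anal.}, 28:259--269, 1997.

\bibitem{PS23} M.~Pierre, D.~Schmitt. Examples of finite time blow up in mass
dissipative reaction-diffusion systems with superquadratic growth. {\em Discrete
Contin. Dyn. Syst.}, 43:1686--1701, 2023.

\bibitem{Souplet} Ph. Souplet. Global existence for reaction-diffusion systems with
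dissipation of mass and quadratic growth. {\em J. Evol. Equ.}, 18:1713--1720, 2018.

\bibitem{Wang} W.~Wang. Blowup profiles for a thermo-diffusive system. Preprint,
arXiv:2612.47828.

\bibitem{Winkler} M.~Winkler. Aggregation vs. global diffusive behavior in the
higher-dimensional Keller--Segel model. {\em J. Differential Equations},
248:2889--2905, 2010.

\end{thebibliography}

\end{document}
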